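\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\bf R}}
\newcommand{\one}{{\bf 1}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N^{+}}
\renewcommand\Im{\operatorname{Im}}

\title[Soliton resolution or blow-up for INLS with a potential]{Soliton resolution or finite time blow-up for a 3D cubic focusing inhomogeneous NLS with a potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55; 35B40; 35B44; 35C08; 35P25}
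\keywords{Inhomogeneous NLS; Potential; Soliton resolution; Scattering; Blow-up.}

\begin{document}

\begin{abstract}
We study the equation
$$
iu_t+\Delta u-Vu+|x|^{-b}\one_\Omega(x)|u|^2u=0,\qquad (t,x)\in\R\times\R^3,
$$
where $0\le b<1$, $V$ is any real continuous potential with compact support, and $\Omega$ is a bounded star-shaped domain whose edges are dense in some patch of its boundary. There are explicit convex domains of this kind arbitrarily close to any ball centered at the origin. We prove that every $H^1$ solution either blows up in finite time, or stays bounded in $H^1$ and, after subtraction of a free wave, converges in $\dot H^1$ to a compact set of standing waves. The data may have any size and need no symmetry. No a priori bound on the solution is assumed, and there is no repulsivity, spectral or genericity hypothesis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

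This paper concerns the long time behavior of all finite energy solutions of
\begin{equation}\label{nls}
\left\{\begin{aligned}
&iu_t+\Delta u-Vu+g(x)|u|^2u=0,\qquad g(x)=|x|^{-b}\one_\Omega(x),\\
&u(0)=u_0\in H^1(\R^3).
\end{aligned}\right.
\end{equation}
Throughout, we assume that
\begin{equation}\label{hV}
0\le b<1,\qquad V:\R^3\to\R\ \text{ is continuous with compact support},
\end{equation}
and that $\Omega$ is a bounded Lipschitz domain which contains the origin and is star-shaped with respect to it. We call $x_0\in\partial\Omega$ an \emph{edge point} if, in suitable orthonormal coordinates, the indicator function of $(\Omega-x_0)/\epsilon$ converges in $L^1_{loc}$ as $\epsilon\to0$ to that of a wedge
\begin{equation}\label{wedge}
S=\{y\in\R^3:\ |\arg(y_1+iy_2)|<\alpha\},\qquad 0<\alpha<\pi,\quad \alpha\ne\tfrac\pi2 .
\end{equation}
The remaining hypothesis involves only an arbitrarily small piece of the boundary:
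\begin{equation}\label{hO}
\text{the edge points are dense in some nonempty relatively open set }\Sigma\subset\partial\Omega .
\end{equation}
For any $R_0,\delta>0$, an example is the convex domain
\begin{equation}\label{example}
\Omega=\Big\{x:\ |x|+\delta\sum_{n\ge1}2^{-n}|x_1\cos n+x_2\sin n|<R_0\Big\}.
\end{equation}
Indeed, off the $x_3$-axis at most one term of the series vanishes, because $\pi$ is irrational. At a boundary point where one does, the subdifferential of the defining norm is a segment and the tangent cone is a wedge. These points fill a dense family of meridians.

Let us recall what is known for $\Omega=\R^3$. Below the mass-energy of the ground state, the scattering criterion for $b=0$, $V=0$ is due to Holmer--Roudenko \cite{HR} and Duyckaerts--Holmer--Roudenko \cite{DHR}. Hong \cite{H} added a repulsive potential, and Farah--Guzm\'an \cite{FG} treated $V=0$, $0<b<\frac12$ for radial data. Our starting point is the paper of Guo--Wang--Yao \cite{GWY}. For $0<b<1$ and repulsive $V$, they proved that radial solutions below the threshold scatter if their kinetic energy is subcritical. For supercritical kinetic energy, and under other conditions on $V$, they showed that the solution either blows up in finite time or is global and unbounded in $H^1$. The latter behavior is called grow-up. The radial assumption was later removed, see Miao--Murphy--Zheng \cite{MMZ} and Dinh \cite{D}. The dynamics at the threshold and slightly above it were described in \cite{CM} and, for $b=0$, in \cite{NS}. Recently Yang \cite{Y} excluded grow-up below the threshold when $b=0$ and $V=0$.

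At large energies two questions remain. Are global solutions bounded? Does a bounded solution split into solitons and radiation, as the soliton resolution conjecture predicts? For the integrable cubic equation on the line, inverse scattering describes the asymptotics \cite{BJM}. For non-integrable equations, Tao proved that bounded radial solutions of the 3d cubic NLS split into a free wave, a smooth localized part and an error tending to zero in $\dot H^1$ \cite{T1}, and he constructed compact attractors in high dimensions \cite{T2,T3}. Related decompositions, with a localized or weakly localized part, are in Liu--Soffer \cite{LS} and Soffer--Wu \cite{SW}; see also \cite{HJW}. In the focusing case these decompositions assume an $H^1$ bound, and they do not show that the localized part is a soliton. The missing ingredient is a rigidity theorem which excludes breathers and all other solutions that emit no radiation. Komech--Komech \cite{KK} proved such a theorem for a Klein--Gordon field whose nonlinearity sits at a single point.

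We answer both questions for \eqref{nls}. The conserved mass and energy are
$$
M(u)=\int|u|^2dx,\qquad E(u)=\frac12\int\big(|\nabla u|^2+V|u|^2\big)dx-\frac14\int g|u|^4dx .
$$
Let $\mathcal Q$ be the set of all $Q\in H^1(\R^3)$, including $Q=0$, which solve
\begin{equation}\label{ell}
-\Delta Q+VQ+\omega Q=g|Q|^2Q\qquad\text{for some }\omega\ge0 .
\end{equation}
The corresponding solutions $e^{i\omega t}Q$ are the standing waves.

\begin{theorem}\label{main}
Assume \eqref{hV} and \eqref{hO}. Let $u_0\in H^1(\R^3)$, and let $u$ be the solution of \eqref{nls} on its maximal forward interval $[0,T_{max})$. Then one of the following holds.

(i) $T_{max}<\infty$ and $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\uparrow T_{max}$.

(ii) $T_{max}=\infty$, and $\limsup_{t\to\infty}\|u(t)\|_{H^1}$ is bounded in terms of $M(u_0)$ and $E(u_0)$. Moreover, there are $u_+\in H^1$ and a nonempty set $\mathcal A\subset\mathcal Q$, compact and connected in $\dot H^1$, such that
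\begin{equation}\label{res}
\lim_{t\to\infty}\ \inf_{Q\in\mathcal A}\big\|u(t)-Q-e^{it\Delta}u_+\big\|_{\dot H^1}=0 .
\end{equation}
Every $Q\in\mathcal A$ satisfies
\begin{equation}\label{dec}
E(Q)+\tfrac12\|\nabla u_+\|_{L^2}^2=E(u_0),\qquad M(Q)+M(u_+)\le M(u_0).
\end{equation}
\end{theorem}

In particular, grow-up does not occur at any energy. The theorem gives criteria for blow-up and scattering in which the potential may be trapping.

\begin{coro}\label{cor}
Assume \eqref{hV} and \eqref{hO}, and put
$$\mathcal Q(u_0)=\{Q\in\mathcal Q:\ M(Q)\le M(u_0),\ E(Q)\le E(u_0)\}.$$

(i) If $\mathcal Q(u_0)$ is empty, then $T_{max}<\infty$.

(ii) Suppose that $\mathcal Q(u_0)=\{0\}$ and $\sup_x\int|V_-(y)||x-y|^{-1}dy<4\pi$, where $V_-=\min\{V,0\}$. Then either $T_{max}<\infty$, or $\|u(t)-e^{it\Delta}u_+\|_{H^1}\to0$ as $t\to\infty$.
\end{coro}

Both results rest on a rigidity theorem, Theorem \ref{rigid}, of which the following is a special case.

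\begin{theorem}\label{liou}
Assume \eqref{hV} and \eqref{hO}. Every solution $u\in C(\R,H^1)$ of \eqref{nls} whose orbit is precompact in $H^1$ is a standing wave.
\end{theorem}

\begin{remark}
(i) With \eqref{example}, equation \eqref{nls} has the nonlinearity of \cite{GWY} on as large a ball as we wish. However, the proof needs both the truncation and \eqref{hO}. It does not cover $\Omega=\R^3$, a ball, or a polyhedron with finitely many edges.

(ii) As in \cite{T1}, the error in \eqref{res} is measured in $\dot H^1$, and hence in $L^p$ for $2<p\le6$. Outside Corollary \ref{cor} (ii) we do not claim convergence in $L^2$. Nor do we claim that $\mathcal A$ is a single orbit $\{e^{i\vartheta}Q\}$, although by connectedness it lies in one if the orbits in $\mathcal Q$ with the energy prescribed by \eqref{dec} are isolated. For the quintic wave equation, resolution with a fixed profile can fail \cite{CHS}.

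(iii) The sign of the nonlinearity matters only in Lemma \ref{virial}, whose conclusion follows from energy conservation in the defocusing case. So alternative (ii) of Theorem \ref{main} holds for every solution of the defocusing equation.
\end{remark}

Here is the idea of the proof. A localized virial estimate bounds the time averages of $\|u\|_{H^1}^2$. Hence late time translates of a global solution converge to a weak solution $U$ which emits no radiation, but which may be singular on a null set of times. Outside $\Omega$, such a solution extends holomorphically to $\Im t>0$. At an edge point, $\nabla U$ has a logarithmic singularity with coefficient $|U|^2U$, so this function extends holomorphically too. Because the edges are dense, the argument can be repeated, and it reaches $|U|^{2k}U$ for every $k$. This forces $|U|$ to be independent of time on $\Sigma$. A second logarithmic term, two derivatives higher, shows that the phase is linear in time. Unique continuation then gives $U=e^{i\omega t}Q$. Working in the Smirnov class lets us pass through the singular times, and this is what excludes grow-up.

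Several ideas come from earlier work. Studying the time spectrum of limit trajectories is the strategy of \cite{KK}. There the spectrum is bounded and the Titchmarsh theorem finishes the proof, whereas here it is only bounded below. The case $k=1$ above is a time-dependent form of the principle that corners always scatter, due to Bl\aa sten--P\"aiv\"arinta--Sylvester \cite{BPS}; see \cite{B,SS} for sources and for the link with free boundaries. The extraction of $u_+$ and the double Duhamel argument follow \cite{T1,T2}. The virial identity was used to obtain space-time bounds in, for instance, \cite{MRS}.

Section 2 collects the local theory and facts on unique continuation and Hardy spaces. Section 3 computes the singularity at an edge. The non-radiating limit is constructed in Section 4 and identified in Section 5. Section 6 excludes grow-up, and Section 7 completes the proofs of Theorem \ref{main} and Corollary \ref{cor}.

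\medskip
\textbf{Notations.} Constants may depend on $b$, $V$, $\Omega$ and, unless stated otherwise, on the solution under study. We fix an open ball $B=B(0,R)$ containing $\overline\Omega\cup\operatorname{supp}V$. The exterior $\Omega_e=\R^3\setminus\overline\Omega$ is connected, since $\Omega$ is star-shaped. We fix $q\in(3,6)$ with $bq<3$, so that $g\in L^q$, and set
$$
r=\frac{4q}{q-1}\in\Big(\frac{24}5,6\Big),\qquad \beta=3\Big(\frac12-\frac1r\Big)<1,\qquad F(u)=Vu-g|u|^2u .
$$
The \emph{spectrum} of a tempered distribution in $t$ is the support of its Fourier transform, normalized so that $e^{i\omega t}$ has spectrum $\{\omega\}$. We write $D=-i\partial_t$ and $\cH=L^2(\R,(1+t^2)^{-1}dt)$.

\section{Preliminaries}

By H\"older's inequality, $F$ is a continuous real polynomial map from $L^r(B)$ to $L^{r'}(B)$. The terms of $E$ containing $V$ and $g$ are continuous on $L^r(B)$, so they converge along weakly convergent sequences in $H^1$.

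\begin{lemma}\label{local}
For $u_0\in H^1$, problem \eqref{nls} has a unique maximal solution, continuous in $H^1$. It conserves $M$ and $E$, and its $H^1$ norm tends to infinity at a finite endpoint of its lifespan. There is $\gamma>0$, independent of $u$, such that if $A\ge2$ and $\|u(t)\|_{H^1}\le A$, then $\|u(s)\|_{H^1}\le2A$ for $|s-t|\le A^{-\gamma}$.
\end{lemma}

\begin{proof}
All but the last assertion is \cite[Theorem 4.3.1]{Caz}. As long as $\|u\|_{H^1}\le2A$ we have $\|u_t\|_{H^{-1}}\lesssim A^3$, and interpolation gives $\|u(s)-u(t)\|_{L^r}\lesssim|s-t|^{(1-\beta)/2}A^2$. The conservation laws then give $\|u(s)\|_{H^1}^2\le A^2+C|s-t|^{(1-\beta)/2}A^5$. We conclude by continuity.
\end{proof}

We need two unique continuation statements.

\begin{lemma}\label{uc1}
Let $O\subset\R^3$ be open and connected. Let $w\in L^\infty(\R,L^2(O))$ have compact spectrum and solve $iw_t+\Delta w=Vw$. If $w=0$ on $\R\times O'$ for some nonempty open $O'\subset O$, then $w=0$.
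\end{lemma}

\begin{proof}
The derivative $w_t$ is the convolution in time of $w$ with a Schwartz function, and this convolution is bounded on $\cH$. So $w\in H^2_{loc}(O,\cH)$ and $\|\Delta w(x)\|_{\cH}\le C\|w(x)\|_{\cH}$. The Carleman inequalities for $\Delta$ compare weighted $L^2$ norms. Summing over an orthonormal basis extends them to $\cH$-valued functions, and the classical proof of unique continuation \cite[Section 17.2]{Ho} applies unchanged.
\end{proof}

\begin{lemma}\label{uc2}
Let $J\subset\R$ be open, and let $Z\in C^1(J,H^2_{loc}(\R^3\setminus\{0\}))$ vanish for $x\in\Omega_e$. Suppose that $|iZ_t+\Delta Z|\le W|Z|$, where $W$ is locally bounded on $J\times(\R^3\setminus\{0\})$. Then $Z=0$.
\end{lemma}

\begin{proof}
We use a standard commutator computation, see \cite{EKPV}. The operator $e^{\tau|x|^2}(i\partial_t+\Delta)e^{-\tau|x|^2}$ has symmetric part $i\partial_t+\Delta+4\tau^2|x|^2$ and antisymmetric part $-\tau(4x\cdot\nabla+6)$. Their commutator is $-8\tau\Delta+32\tau^3|x|^2$. Hence, for $\tau>0$ and compactly supported $w$,
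\begin{equation}\label{carl}
32\tau^3\big\||x|e^{\tau|x|^2}w\big\|_{L^2_{t,x}}^2\le\big\|e^{\tau|x|^2}(i\partial_t+\Delta)w\big\|_{L^2_{t,x}}^2 .
\end{equation}
Fix $t_0\in J$ and $\delta>0$. Let $\chi\in C_c^\infty(J)$ equal $1$ for $|t-t_0|\le\eta$, and let $\zeta(x)$ be smooth, equal to $0$ for $|x|\le\delta$ and to $1$ for $|x|\ge2\delta$. Put $\varphi=|x|^2-R^2\eta^{-2}(t-t_0)^2$. Then $\varphi\le4\delta^2$ on the part of $\operatorname{supp}Z$ where a derivative of $\chi\zeta$ is nonzero. Applying \eqref{carl} to $w=e^{\tau(\varphi-|x|^2)}\chi\zeta Z$ gives, for $\tau\ge1$,
$$
\tau^{3/2}\delta\,\|e^{\tau\varphi}\chi\zeta Z\|_{L^2_{t,x}}\le C\tau\|e^{\tau\varphi}\chi\zeta Z\|_{L^2_{t,x}}+Ce^{4\tau\delta^2}.
$$
Letting $\tau\to\infty$, we get $Z=0$ where $\varphi>4\delta^2$. Thus $Z(t_0,x)=0$ for $|x|>2\delta$.
\end{proof}

Let $\cN$ be the Smirnov class of the upper half-plane, that is, the algebra of quotients $f_1/f_2$ with $f_1,f_2\in H^\infty$ and $f_2$ outer. We identify its elements with their nontangential boundary values. We shall use the inner-outer factorization and Smirnov's theorem: a function in $\cN$ with boundary values in $L^p((1+t^2)^{-1}dt)$ belongs to $H^p$ of the disc, after conformal mapping \cite[Chapter 2]{Du}.

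\begin{lemma}\label{hardy}
(i) If $f\in\cH$ has spectrum in $[0,\infty)$, then $f\in\cN$.

(ii) Let $A\in\cH$, $A\ge2$. If $f_n\in\cN$, $|f_n|\le CA^C$ with $C$ independent of $n$, and $f_n\to f$ almost everywhere, then $f\in\cN$.

(iii) If $f\in\cH$ and $|f|^{2k}f\in\cN$ for all integers $k\ge0$, then $|f|$ is constant almost everywhere.

(iv) A tempered distribution with spectrum in $[0,\infty)$ which vanishes on an open interval is zero.
\end{lemma}

\begin{proof}
(i) Let $h=f/(t+i)\in L^2$. On $(-\infty,0)$ we have $\hat h'+\hat h=0$, and so $\hat h=0$ there. By the Paley--Wiener theorem $h\in\cN$. Also $t+i\in\cN$.

(ii) This is a form of the Khinchin--Ostrowski theorem. Let $O$ be an outer function with modulus $A^{-C}$ on $\R$. By Smirnov's theorem $Of_n$ is bounded in $H^\infty$. This space is weak-$*$ closed in $L^\infty$, so $Of\in H^\infty$.

(iii) Assume $f\ne0$, and let $\Theta$ be its inner factor. The function $|f|^2=(|f|^2f)/f$ is a quotient of elements of $\cN$. It is therefore an outer function times $\Theta_1/\Theta_2$, where $\Theta_1,\Theta_2$ are coprime inner functions. The hypothesis says that $\Theta_2^k$ divides $\Theta$, so $|\Theta|\le|\Theta_2|^k$ in the half-plane for every $k$. Hence $\Theta_2$ is constant and $|f|^2\in\cN$. By Smirnov's theorem $|f|^2$ belongs to the Hardy space $H^1$ of the disc. Its boundary values are real, so it is constant.

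(iv) The distribution is the boundary value of a holomorphic function in the upper half-plane, which vanishes by \cite[Theorem 3.1.15]{Ho}.
\end{proof}

\section{Logarithmic singularity at an edge}

Let $x_0$ be an edge point, and use the coordinates of \eqref{wedge}. Every ball centered on $\partial S$ meets both $S$ and its complement in positive measure. For small $\epsilon$ it must then meet the boundary of $(\Omega-x_0)/\epsilon$. Therefore
\begin{equation}\label{faces}
\text{for each }y\in\partial S\text{ there are }y_\epsilon\to y\text{ with }x_0+\epsilon y_\epsilon\in\partial\Omega .
\end{equation}
Since $\alpha\ne\pi/2$, the set $\partial S$ spans $\R^3$. This gives the first lemma at the edge points, and then on all of $\Sigma$ by \eqref{hO}.

\begin{lemma}\label{grad}
If $O$ is open and $G\in C^1(O)$ vanishes on $\Sigma\cap O$, then $\nabla G=0$ on $\Sigma\cap O$.
\end{lemma}

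For a function $f$ defined near $x_0$, we write
$$
\cL f(y)=\lim_{\epsilon\to0}\frac{f(x_0+\epsilon y)-f(x_0)}{\epsilon\log(1/\epsilon)}
$$
if the limit exists uniformly for $y$ in bounded sets. Note that $\cL f=0$ if $|f(x)-f(x_0)|\lesssim|x-x_0|$. Let $\Phi(x)=-|x|/8\pi$, so that $\Delta\Phi=-1/(4\pi|x|)$ is the fundamental solution of $\Delta$.

\begin{lemma}\label{edge}
There are real numbers $a\ne0$ and $c$, depending only on $\alpha$, such that
\begin{equation}\label{Pi}
\Pi(y)=a(y_1^4-y_2^4)+c(y_1^4-6y_1^2y_2^2+y_2^4)
\end{equation}
has the following property. Let $h$ be bounded and supported in $B$, and let $h=h_0+h_1\one_\Omega$ near $x_0$, with $h_0,h_1$ continuous. Then
$$
\cL\nabla^3(\Phi*h)=h_1(x_0)\nabla^3\Pi .
$$
For bounded $y$ and small $\epsilon$, the quotients defining the left side are $O(\|h\|_{L^\infty})$.
\end{lemma}

\begin{proof}
Let $k$ be a third derivative of $\Phi$. It is homogeneous of degree $-2$, and $\nabla k$ is even. Let $|y|\le Y$. Estimating directly for $|w|\le2Y\epsilon$ and using Taylor's formula elsewhere, we find
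$$
k*h(x_0+\epsilon y)-k*h(x_0)=\epsilon y\cdot\int_{\epsilon<|w|<1}\nabla k(w)h(x_0+w)dw+O(\epsilon\|h\|_{L^\infty}).
$$
This proves the bound. By the divergence theorem and homogeneity, $\nabla k$ has mean zero on the unit sphere $\mathbb S^2$. So, by scaling and the definition of an edge point, the integral over $s<|w|<es$ tends to $h_1(x_0)\int_{S\cap\mathbb S^2}\nabla k$ as $s\to0$. Averaging over the $\log(1/\epsilon)+O(1)$ such shells proves the formula, where $\Pi$ is the homogeneous quartic polynomial defined by
$$
\nabla^4\Pi=\int_{S\cap\mathbb S^2}\nabla^4\Phi .
$$

It remains to identify $\Pi$. The integral of $\partial_3k$ over $S\cap\{1<|w|<e\}$ is zero, because the faces of $S$ are parallel to the third axis and the fluxes through the two spheres cancel. Thus $\Pi$ does not depend on $y_3$. It is even in $y_2$ by symmetry, and $\Delta^2\Pi=0$ since $\Delta^2\Phi=0$ away from the origin. Hence it has the form \eqref{Pi}. Finally,
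$$
48a=(\partial_1^2-\partial_2^2)\Delta\Pi=-\frac3{4\pi}\int_{S\cap\mathbb S^2}(w_1^2-w_2^2)=-\frac{\sin2\alpha}\pi\ne0 .\qedhere
$$
\end{proof}

\begin{coro}\label{edge2}
Let $G$ be bounded in a ball around $x_0$, and let $\Delta G=h_0+h_1\one_\Omega$ there, with $h_0,h_1$ bounded and continuous. Then
$$
\cL\nabla G(y)=24a\,h_1(x_0)\,(y_1,-y_2,0),
$$
and the quotients defining the left side are $O(\|G\|_{L^\infty}+\|\Delta G\|_{L^\infty})$.
\end{coro}

\begin{proof}
If $\zeta$ is a cutoff equal to $1$ near $x_0$, then $G-\Delta\Phi*(\zeta\Delta G)$ is harmonic near $x_0$. Moreover $\Delta\Pi=12a(y_1^2-y_2^2)$.
\end{proof}

\section{Existence and regularity of a non-radiating element}

We start from the only bound available for an arbitrary global solution.

\begin{lemma}\label{virial}
If $T_{max}=\infty$, there is $C_0$, depending on $u$ only through $M(u_0)$ and $E(u_0)$, such that
\begin{equation}\label{avg}
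\int_T^{T+1}\Big(\|u(t)\|_{H^1}^2+\int g|u(t)|^4dx\Big)dt\le C_0\qquad\text{for all }T\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
Take $\phi$ smooth and radial, equal to $|x|^2$ on $B$ and constant outside a larger ball, with $\nabla^2\phi\le2\,\mathrm{Id}$. Put $\rho=|u|^2$ and $I(t)=\int\phi\rho\,dx$. The localized virial identity reads
$$
I''=4\int\nabla^2\phi(\nabla u,\nabla\bar u)-\int\rho\,\Delta^2\phi+4\int(V-g\rho)(3\rho+x\cdot\nabla\rho).
$$
No derivative falls on $V$ or $g$, and the identity follows by mollification in $x$, because $F(u)\in L^{r'}$ with $r'>6/5$ and $|x|F(u)\in L^2$. Since $x\cdot n\ge0$ on $\partial\Omega$, the divergence theorem gives $\int g\,x\cdot\nabla(\rho^2)\ge-(3-b)\int g\rho^2$. By the conservation laws, $\int g\rho^2=2\|\nabla u\|_{L^2}^2+O(1)$. Therefore
$$
I''\le8\|\nabla u\|_{L^2}^2-2(3+b)\int g\rho^2+C(1+\|\nabla u\|_{L^2})\le C'-2\|\nabla u\|_{L^2}^2 .
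$$
Integrate this against a nonnegative cutoff which is supported in $(T-1,T+2)$ and equals $1$ on $[T,T+1]$. As $|I|\lesssim M(u_0)$, we obtain \eqref{avg}.
\end{proof}

\begin{definition}\label{def}
A \emph{non-radiating element} is a bounded, weakly continuous map $U:\R\to L^2(\R^3)$ with the following two properties.

(a) We have $\sup_T\int_T^{T+1}\|F(U(t))\|_{L^1}dt<\infty$ and, for all $t$,
\begin{equation}\label{duh}
U(t)=-i\int_{-\infty}^te^{i(t-s)\Delta}F(U(s))ds=i\int_t^\infty e^{i(t-s)\Delta}F(U(s))ds\quad\text{in }\mathcal S'(\R^3).
\end{equation}

(b) There is a measurable $A:\R\to[2,\infty]$ with $\sup_T\int_T^{T+1}A^2dt<\infty$, such that $\|U(s)\|_{H^1}\le2A(t)$ whenever $A(t)<\infty$ and $|s-t|\le A(t)^{-\gamma}$.
\end{definition}

The integrals in \eqref{duh} converge absolutely when paired with $\phi\in\mathcal S(\R^3)$, because
\begin{equation}\label{disp}
\|e^{i\tau\Delta}\phi\|_{L^\infty}\le C_\phi(1+|\tau|)^{-3/2}.
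\end{equation}
It follows that $\langle U(t),\phi\rangle$ is locally absolutely continuous, and that $iU_t+\Delta U=F(U)$ in the sense of distributions.

\begin{proposition}\label{limit}
Let $T_{max}=\infty$. Then $e^{-it\Delta}u(t)$ converges weakly in $L^2$ to some $u_+$ as $t\to\infty$. Every sequence $t_n\to\infty$ has a subsequence along which, for some non-radiating element $U$,
$$
u(t_n+t)\rightharpoonup U(t)\ \text{ in }L^2\text{ for all }t,\qquad F(u(t_n+\cdot))\to F(U)\ \text{ in }L^1_{loc}(\R,L^1).
$$
\end{proposition}

\begin{proof}
By H\"older's inequality, $\|F(u)\|_{L^1}\lesssim1+(\int g|u|^4)^{3/4}$. By \eqref{avg}, this quantity is uniformly bounded in $L^{4/3}$ on unit time intervals. Duhamel's formula, \eqref{disp} and mass conservation now give the weak limit $u_+$, together with
\begin{equation}\label{duh2}
u(t)=e^{it\Delta}u_0-i\int_0^te^{i(t-s)\Delta}F(u)ds=e^{it\Delta}u_++i\int_t^\infty e^{i(t-s)\Delta}F(u)ds .
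\end{equation}

The translates $u_n=u(t_n+\cdot)$ are bounded in $L^\infty L^2\cap L^2_{loc}H^1$, and $\partial_tu_n$ is bounded in $L^{4/3}_{loc}H^{-2}$. By the Arzel\`a--Ascoli and Aubin--Lions theorems, a subsequence converges to some $U$, weakly in $L^2$ at every time, and almost everywhere in $\R\times\R^3$. The functions $|u_n|^3$ are bounded in $L^{4/3}(g\,dx\,dt)$ on bounded time intervals. So Vitali's theorem gives the convergence of $F(u_n)$.

Evaluate \eqref{duh2} at time $t_n+t$. The free waves tend weakly to zero, and the tails of the integrals are uniformly small by \eqref{disp}. This proves (a). For (b), take $A(t)=2+\liminf_n\|u_n(t)\|_{H^1}$ and use Fatou's lemma and Lemma \ref{local}.
\end{proof}

For the rest of this section and in the next one, $U$ is a non-radiating element. Let $J$ be the union of the intervals $\{s:|s-t|<\frac12A(t)^{-\gamma}\}$ over all $t$ with $A(t)<\infty$. It is an open set of full measure.

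\begin{proposition}\label{reg}
For every $p<\infty$ we have $U\in C^\infty(J,W^{2,p}_{loc}(B\setminus\{0\}))$. For every $j\ge0$ and every open $B'\Subset B\setminus\{0\}$ there is $C$ such that
\begin{equation}\label{temp}
\|\partial_t^jU(t)\|_{W^{2,p}(B')}\le CA(t)^C\qquad\text{whenever }A(t)<\infty .
\end{equation}
\end{proposition}

\begin{proof}
Let $K(t)=-i\one_{t>0}\one_Be^{it\Delta}\one_B$. By \eqref{duh}, $U=K*F(U)$ on $B$, the convolution being in time. The dispersive estimate and the explicit kernel of $e^{it\Delta}$ give, for $t>0$,
\begin{equation}\label{K}
\|K(t)\|_{L^{r'}\to L^r}\lesssim t^{-\beta},\qquad \|\partial_t^jK(t)\|_{L^1\to L^\infty}\lesssim_j t^{-3/2}(1+t^{-2j}).
\end{equation}
Hence $K$ is integrable with values in the operators from $L^{r'}(B)$ to $L^r(B)$. Splitting the integral at $t=h^{1/3}$, we also get, for $0<h<1$ and some $\delta>0$,
$$
\int\|K(t+h)-K(t)\|_{L^{r'}\to L^r}dt\lesssim h^{(1-\beta)/3}+h^{1/6}\lesssim h^\delta .
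$$
So the Littlewood--Paley piece of $K$ at time frequency $2^l$ has $L^1$ norm $O(2^{-l\delta})$. Let $\mathcal C^s$ denote the H\"older--Zygmund space in time for $s>0$, and $L^\infty$ for $s=0$. Then convolution with $K$ maps $\mathcal C^s(\R,L^{r'}(B))$ into $\mathcal C^{s+\delta}(\R,L^r(B))$.

Fix $t_0$ with $A=A(t_0)<\infty$, and let $I_l=\{|t-t_0|\le(\frac12+2^{-l-1})A^{-\gamma}\}$. We claim that
$$
\|U\|_{\mathcal C^{l\delta}(I_l,L^r(B))}\le C_lA^{C_l},
$$
with $C_l$ independent of $t_0$. For $l=0$ this is property (b). Assume it for $l$. Take a cutoff $\chi$ supported in $I_l$ and equal to $1$ within distance $2^{-l-3}A^{-\gamma}$ of $I_{l+1}$. Since $F$ is polynomial, the norm of $\chi F(U)$ in $\mathcal C^{l\delta}(\R,L^{r'}(B))$ is bounded by a power of $A$. So $K*(\chi F(U))$ obeys the bound for $l+1$. By \eqref{K} and property (a), $K*((1-\chi)F(U))$ is smooth on $I_{l+1}$ with values in $L^\infty(B)$, and each of its derivatives is bounded by a power of $A$. The claim follows.

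Away from the origin $g$ is bounded. Thus $\Delta\partial_t^jU=\partial_t^jF(U)-i\partial_t^{j+1}U$ is locally in $L^{r/3}$ there, and $r/3>3/2$. Interior elliptic estimates show that every $\partial_t^jU$ is locally bounded in $B\setminus\{0\}$. A second application gives the $W^{2,p}$ bounds. All constants remain polynomial in $A$.
\end{proof}

The next result is a time-dependent form of Rellich's lemma. It uses both identities in \eqref{duh}.

\begin{proposition}\label{spec}
The restriction of $U$ to $\R\times\Omega_e$ has spectrum in $[0,\infty)$.
\end{proposition}

\begin{proof}
Subtracting the two formulas in \eqref{duh} gives
\begin{equation}\label{shell}
\int_\R\langle F(U(s)),e^{is\Delta}\phi\rangle ds=0,\qquad\phi\in\mathcal S(\R^3).
\end{equation}
Let $m\in C_c^\infty(-\infty,0)$ and $\chi(t)=\int e^{-i\omega t}m(\omega)d\omega$. Let $\zeta(x)=\zeta_0(|x|)Y(x/|x|)$, where $\zeta_0\in C_c^\infty(R,\infty)$ and $Y$ is a spherical harmonic of degree $\ell$. By the first formula in \eqref{duh}, \eqref{disp} and Fubini's theorem,
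$$
\int\chi(t)\langle U(t),\zeta\rangle dt=-i\int\langle F(U(s)),z(s)\rangle ds,\qquad
z(s)=\int\overline{m(\omega)}e^{i\omega s}\int_0^\infty e^{i\tau(\omega-\Delta)}\zeta\,d\tau\,d\omega .
$$
For $\omega=-k^2$ with $k>0$, the inner integral is the convolution of $\zeta$ with $ie^{-ik|x|}/(4\pi|x|)$. By the addition theorem for spherical Bessel functions, on $B$ it is a multiple of $j_\ell(k|x|)Y(x/|x|)$. In other words, on $B$ it equals
$$
c(k)\int_{\mathbb S^2}e^{ik\sigma\cdot x}Y(\sigma)d\sigma,\qquad c\in C^\infty(0,\infty).
$$
Consequently $z(s)=e^{is\Delta}\phi$ on $B$ for all $s$, with $\hat\phi\in C_c^\infty(\R^3\setminus\{0\})$. As $F(U)$ is supported in $B$, \eqref{shell} gives $\int\chi\langle U,\zeta\rangle dt=0$.

These functions $\zeta$ span a dense subspace of $L^2(|x|>R)$. So $m(D)U=0$ for $|x|>R$, for every such $m$. In $\Omega_e$ the equation is linear, and Lemma \ref{uc1} gives $m(D)U=0$ there.
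\end{proof}

\section{Rigidity result}

\begin{theorem}\label{rigid}
Assume \eqref{hV} and \eqref{hO}. Every non-radiating element is a standing wave $U(t)=e^{i\omega t}Q$, with $Q\in\mathcal Q$.
\end{theorem}

Hypothesis \eqref{hO} is preserved when $\Sigma$ is shrunk. We may thus assume that $\Sigma=\partial\Omega\cap B'$ for a small ball $B'\Subset B\setminus\{0\}$. For $t\in J$, the function $U(t)$ and all its time derivatives belong to $C^{1,1/2}(B')$. We first determine the modulus of $U$ on $\Sigma$, and then its phase.

\begin{lemma}\label{modulus}
For every $x\in\Sigma$, the functions $U(\cdot,x)$ and $\nabla U(\cdot,x)$ belong to $\cN$, and $|U(t,x)|$ does not depend on $t\in J$.
\end{lemma}

\begin{proof}
Let $G_k=|U|^{2k}U$. We show by induction that $G_k(\cdot,x)\in\cN$ for all $x\in\Sigma$. Every limit taken below holds for each $t$ with $A(t)<\infty$. It is also dominated by $CA(t)^C$, by \eqref{temp} and the bound in Corollary \ref{edge2}. So these limits preserve $\cN$, by Lemma \ref{hardy} (ii).

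By Proposition \ref{spec} and Lemma \ref{hardy} (i), $U(\cdot,x)\in\cN$ for almost every $x\in\Omega_e$. Letting $x$ tend to a point of $\Sigma$ gives the case $k=0$.

Assume the statement for $k$, and let $x_0\in\Sigma$ be an edge point. For $y\in\partial S$ and $y_\epsilon$ as in \eqref{faces},
$$
y\cdot\nabla G_k(\cdot,x_0)=\lim_{\epsilon\to0}\epsilon^{-1}\big(G_k(\cdot,x_0+\epsilon y_\epsilon)-G_k(\cdot,x_0)\big)\in\cN .
$$
Since $\partial S$ spans $\R^3$, we have $\nabla G_k(\cdot,x_0)\in\cN$. By density, $\nabla G_k(\cdot,x)\in\cN$ for all $x\in\Sigma$.

The real differential of $z\mapsto|z|^{2k}z$ sends $|z|^2z$ to $(2k+1)|z|^{2k+2}z$. As $\Delta U=VU-iU_t-g|U|^2U$, the chain rule gives
$$
\Delta G_k=h_0-(2k+1)|x|^{-b}G_{k+1}\one_\Omega\quad\text{in }B',
$$
where $h_0$ is continuous in $x$ and $|h_0|\le CA^C$. By Corollary \ref{edge2},
$$
\lim_{\epsilon\to0}\frac{\nabla G_k(\cdot,x_0+\epsilon y_\epsilon)-\nabla G_k(\cdot,x_0)}{\epsilon\log(1/\epsilon)}
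=-24a(2k+1)|x_0|^{-b}G_{k+1}(\cdot,x_0)\,(y_1,-y_2,0).
$$
The quotients on the left belong to $\cN$. Choosing $y\in\partial S$ off the third axis, we get $G_{k+1}(\cdot,x_0)\in\cN$. By density the same holds on all of $\Sigma$, which completes the induction.

The trace theorem gives $\int_\Sigma|U(t,x)|^2dS\lesssim A(t)^2$. Hence $U(\cdot,x)\in\cH$ for almost every $x\in\Sigma$, and for such $x$ Lemma \ref{hardy} (iii) shows that $|U(\cdot,x)|$ is constant almost everywhere. We conclude by the continuity of $U$ on $J\times\Sigma$.
\end{proof}

\begin{lemma}\label{phase}
After shrinking $B'$, there is $\omega\ge0$ such that $U_t=i\omega U$ on $J\times\Sigma$.
\end{lemma}

\begin{proof}
If $U=0$ on $J\times\Sigma$, take $\omega=0$. Otherwise, by Lemma \ref{modulus}, we can shrink $B'$ so that $U$ has no zero on $J\times\Sigma$. Near any point of this set write $U=e^{\lambda+i\theta}$, with $\lambda$ and $\theta$ real. The derivatives of $\theta$ do not depend on the branch. With $\Gamma=\theta_t+|\nabla\theta|^2$, the equation becomes
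\begin{align}
\Delta\lambda&=\Gamma-|\nabla\lambda|^2+V-g|U|^2,\label{lam}\\
\Delta\theta&=-\lambda_t-2\nabla\lambda\cdot\nabla\theta .\label{the}
\end{align}
By \eqref{the}, its time derivative and Schauder estimates, $\theta$ and $\theta_t$ are $C^{2,1/2}$ in $x$. So $\Gamma$ is $C^{1,1/2}$ in $x$.

\emph{Step 1. On $\Sigma$, the quantities $\nabla\lambda$, $\Gamma$ and $\nabla\Gamma$ do not depend on $t\in J$.}

Fix $t,t'\in J$ and let $d=\lambda(t)-\lambda(t')$. By Lemmas \ref{modulus} and \ref{grad}, $d$ and $\nabla d$ vanish on $\Sigma$. The function $g(|U(t)|^2-|U(t')|^2)$ is Lipschitz near $\Sigma$, because its second factor vanishes there. By \eqref{lam}, $\Delta d$ is H\"older continuous, and so $d\in C^2$. Lemma \ref{grad}, applied to $\nabla d$, gives $\nabla^2d=0$ on $\Sigma$. Then \eqref{lam} gives $\Gamma(t)=\Gamma(t')$ on $\Sigma$. One more application of Lemma \ref{grad} gives $\nabla\Gamma(t)=\nabla\Gamma(t')$ there.

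\emph{Step 2. Let $x_0\in\Sigma$ be an edge point, and let $\xi(t)=\nabla\theta(t,x_0)$ in the coordinates of \eqref{wedge}. Then $\xi_1^2$ and $\xi_2^2$ do not depend on $t\in J$.}

We compute $\cL\nabla\Gamma$ at a fixed time. Let $\zeta$ be a cutoff with small support, equal to $1$ near $x_0$, and let $\Psi=\Phi*(\zeta\Delta\lambda)$. By \eqref{lam} and Lemma \ref{edge},
$$
\cL\nabla^3\Psi=-\kappa\nabla^3\Pi,\qquad\kappa=|x_0|^{-b}|U(t,x_0)|^2>0,
$$
and $\kappa$ is independent of $t$. Put $\theta_1=\theta+2\xi\cdot\nabla\Psi$. Near $x_0$ the function $\Delta\Psi-\lambda$ is harmonic. So \eqref{the} gives $\Delta\theta_1=f_1+f_2$ near $x_0$, where $f_1\in C^{1,1/2}$ and
$$
f_2=-2(\nabla\theta-\xi)\cdot(\nabla\lambda-\nabla\lambda(x_0)).
$$
On the ball $B(x_0,s)$ we have $|f_2|\lesssim s^{3/2}$ and $[f_2]_{C^{1/2}}\lesssim s$. We claim that
\begin{equation}\label{lip}
|\nabla^2\theta_1(x)-\nabla^2\theta_1(x_0)|\lesssim|x-x_0| .
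\end{equation}
Up to a $C^3$ function, $\theta_1$ is the Newtonian potential of a localization of $f_2$. Let $s=|x-x_0|$, and split $f_2$ with a smooth cutoff equal to $1$ on $B(x_0,2s)$ and supported in $B(x_0,4s)$. The inner part contributes $O(s^{3/2})$ to the Hessian, by the scaled Schauder estimate. The outer part contributes at most $Cs\int_{|w|<1}|w|^{-4}|w|^{3/2}dw\lesssim s$ to the difference in \eqref{lip}. This proves the claim.

It follows that $\cL\nabla^2\theta=2\kappa\nabla^2(\xi\cdot\nabla\Pi)$. Now $\nabla\Gamma=\nabla\theta_t+2(\nabla^2\theta)\nabla\theta$, and both $\nabla\theta_t$ and $\nabla\theta$ are Lipschitz. Therefore
$$
\cL\nabla\Gamma=4\kappa\,\nabla\big((\xi\cdot\nabla)^2\Pi\big).
$$
By Step 1 and \eqref{faces}, the left side is independent of $t$ at each $y\in\partial S$. Being linear in $y$, it is independent of $t$ at every $y$. So the quadratic form $(\xi\cdot\nabla)^2\Pi$ does not depend on $t$. By \eqref{Pi}, its coefficients of $y_1^2$ and $y_2^2$ are
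$$
12\big(a\xi_1^2+c(\xi_1^2-\xi_2^2)\big)\qquad\text{and}\qquad-12\big(a\xi_2^2+c(\xi_1^2-\xi_2^2)\big).
$$
Their sum is $12a(\xi_1^2-\xi_2^2)$, and $a\ne0$. Hence $\xi_1^2-\xi_2^2$ is constant, and then so are $\xi_1^2$ and $\xi_2^2$.

\emph{Step 3. At an edge point $x_0\in\Sigma$, $\theta_t(t,x_0)$ is a nonnegative constant on $J$.}

By Steps 1 and 2, there is a constant $c_0$ with
\begin{equation}\label{HJ}
\theta_t(t,x_0)+\xi_3(t)^2=c_0,\qquad t\in J .
\end{equation}
The function $\Theta=U(\cdot,x_0)/|U(\cdot,x_0)|$ belongs to $\cN$ and has modulus one, so it is inner. Its boundary values are continuous on $J$. By reflection it extends holomorphically across $J$, and there $\theta_t=-i\Theta'/\Theta$. Moreover $i\xi_3=\partial_3U/U-\partial_3\lambda$, where $\partial_3U(\cdot,x_0)\in\cN$ and $\partial_3\lambda(\cdot,x_0)$ is constant. Thus $\xi_3$ extends meromorphically to the upper half-plane.

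The holomorphic function $\Theta^2(-i\Theta'/\Theta+\xi_3^2-c_0)$ has nontangential limit zero almost everywhere. By Privalov's uniqueness theorem \cite[Chapter III]{Ko} it vanishes identically. At a zero of $\Theta$, the quotient $\Theta'/\Theta$ would have a simple pole, while every pole of $\xi_3^2$ has even order. So $\Theta$ has no zeros, and
$$
\Theta(z)=e^{i\vartheta}e^{i\omega_0z}\exp\Big(i\int\Big(\frac1{s-z}-\frac s{1+s^2}\Big)d\mu(s)\Big),
$$
with $\omega_0\ge0$ and a nonnegative measure $\mu$ carried by $\R\setminus J$. By \eqref{HJ},
$$
\theta_t(t,x_0)=\omega_0+\int\frac{d\mu(s)}{(s-t)^2}\le c_0\qquad\text{for }t\in J,
$$
and so for almost every $t$. Since $(s-t)^{-2}$ is not integrable in $t$ near $s$, integration over bounded intervals shows that $\mu=0$.

\emph{Step 4. Conclusion.}

By density, $\theta_t$ is nonnegative and independent of $t\in J$ on all of $\Sigma$. By Lemma \ref{grad}, $\nabla\theta_t$ is independent of $t$ there too. So is $|\nabla\theta|^2=\Gamma-\theta_t$. Hence $0=\partial_t^2|\nabla\theta|^2=2|\nabla\theta_t|^2$ on $J\times\Sigma$. As $\Sigma$ is locally a Lipschitz graph, $\theta_t$ equals a constant $\omega\ge0$ on $J\times\Sigma$ after we shrink $B'$. Since $\lambda_t=0$ there, the lemma follows.
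\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $Z=U_t-i\omega U$. By Lemmas \ref{phase} and \ref{grad}, $Z$ and $\nabla Z$ vanish on $J\times\Sigma$. On the connected open set $O=\Omega_e\cup B'$, consider the distributions
$$
\widetilde Z=(\partial_t-i\omega)(\one_{\Omega_e}U),\qquad T=(i\partial_t+\Delta-V)\widetilde Z .
$$
For $t\in J$ the Cauchy data of $Z$ on $\Sigma$ vanish, so $\Delta(\one_{\Omega_e}Z)=\one_{\Omega_e}\Delta Z$ in $B'$. The equation then gives $T=0$ on $J\times O$. For each $\zeta\in C_c^\infty(O)$, the pairing $\langle T,\zeta\rangle$ is a tempered distribution in $t$ with spectrum in $[0,\infty)$, by Proposition \ref{spec}. Lemma \ref{hardy} (iv) shows that $T=0$ on $\R\times O$.

For every $m\in C_c^\infty(\R)$, the function $m(D)\widetilde Z$ vanishes on $\R\times(B'\cap\Omega)$, and hence on $\R\times O$ by Lemma \ref{uc1}. Thus $Z=0$ on $\R\times\Omega_e$.

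Differentiating the equation for $e^{-i\omega t}U$ in time, we find
$$
|iZ_t+\Delta Z|\le\big(|V|+3g|U|^2\big)|Z|\qquad\text{on }J\times(\R^3\setminus\{0\}).
$$
By Proposition \ref{reg} and Lemma \ref{uc2}, $Z=0$ for $t\in J$. For $\phi\in\mathcal S(\R^3)$, the function $e^{-i\omega t}\langle U(t),\phi\rangle$ is locally absolutely continuous, and its derivative vanishes on $J$, which has full measure. So $U(t)=e^{i\omega t}Q$ for all $t$. By Definition \ref{def}, $Q$ belongs to $H^1$ and solves \eqref{ell}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liou}]
Precompactness implies $e^{-it\Delta}u(t)\rightharpoonup0$ as $t\to\pm\infty$. Duhamel's formula then gives \eqref{duh}. So $u$ is a non-radiating element with constant $A$, and Theorem \ref{rigid} applies.
\end{proof}

\section{Exclusion of grow-up}

\begin{proposition}\label{bdd}
If $T_{max}=\infty$, then $\limsup_{t\to\infty}\|u(t)\|_{H^1}\le C_1$, where $C_1$ depends on $u$ only through $M(u_0)$ and $E(u_0)$.
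\end{proposition}

\begin{proof}
Let $C_0$ be as in \eqref{avg}, and suppose that $\limsup_{t\to\infty}\|u(t)\|_{H^1}>L>C_0^{1/2}$. Every late unit interval contains a time at which $\|u\|_{H^1}^2\le C_0$. By continuity, there are $t_n\to\infty$ with $\|u(t_n)\|_{H^1}=L$.

By Proposition \ref{limit} and Theorem \ref{rigid}, along a subsequence $u(t_n+t)\rightharpoonup e^{i\omega t}Q$ in $L^2$ for every $t$. Fatou's lemma and \eqref{avg} give $\|Q\|_{H^1}^2\le C_0$. At $t=0$ the convergence holds weakly in $H^1$. Passing to the limit in the conservation laws, we obtain
$$
L^2=M(u_0)+2E(u_0)-\int V|Q|^2+\frac12\int g|Q|^4 .
$$
The right side is bounded in terms of $M(u_0)$, $E(u_0)$ and $C_0$. This bounds $L$.
\end{proof}

\section{Soliton resolution and scattering result}

Let $u$ be a global solution. By Proposition \ref{bdd} it is bounded in $H^1$. Hence $u_+\in H^1$, and $F(u)$ is bounded in $L^1\cap L^{r'}$. The function
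$$
v(t)=u(t)-e^{it\Delta}u_+
$$
solves $iv_t+\Delta v=F(u)$, and $e^{-it\Delta}v(t)\rightharpoonup0$ in $H^1$.

\begin{proposition}\label{comp}
Every sequence $t_n\to\infty$ has a subsequence along which $v(t_n)$ converges in $\dot H^1$ to an element of $\mathcal Q$.
\end{proposition}

\begin{proof}
By Proposition \ref{limit} and Theorem \ref{rigid}, we may assume that $u(t_n+\cdot)$ converges to $U(t)=e^{i\omega t}Q$ in the sense of that proposition. Then $v(t_n)\rightharpoonup Q$ in $H^1$.

For dyadic $N$, let $P_N$ be the Littlewood--Paley projection to $N/2\le|\xi|\le2N$, and let $k_N(\tau,x)$ be the kernel of $P_N^2e^{i\tau\Delta}$. We have $|k_N|\lesssim\min(N^3,|\tau|^{-3/2})$. For $|x|\le2R$ and $N|\tau|\ge8R$, integration by parts gives $|k_N|\lesssim N^3(N^2|\tau|)^{-3}$. Hence, for $|x|\le2R$,
\begin{equation}\label{kN}
|k_N|\le C_N(1+|\tau|)^{-3},\qquad\text{and}\qquad|k_N|\lesssim|\tau|^{-3/2}(1+N|\tau|)^{-3/2}\ \text{ if }N\ge1 .
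\end{equation}
Suppose that $w\in L^\infty L^2$ solves $iw_t+\Delta w=f$ on $[0,\infty)$, where $f\in L^\infty L^1$ is supported in $B$, and that $e^{-it\Delta}w(t)\rightharpoonup0$. Pairing the Duhamel formulas from time $0$ and from time $+\infty$ gives
\begin{equation}\label{dd}
\|P_Nw(t)\|_{L^2}^2=\langle P_N^2e^{it\Delta}w(0),w(t)\rangle-\int_0^t\!\int_t^\infty\langle P_N^2e^{i(s'-s)\Delta}f(s),f(s')\rangle\,ds'\,ds .
\end{equation}
The double integral converges absolutely by \eqref{kN}.

\emph{Fixed frequencies.} Apply \eqref{dd} to $w=v$ at $t=t_n$. The first term tends to zero. By \eqref{kN} and the convergence of $F(u(t_n+\cdot))$,
$$
\|P_Nv(t_n)\|_{L^2}^2\to-\int_{-\infty}^0\int_0^\infty\langle P_N^2e^{i(s'-s)\Delta}F(U(s)),F(U(s'))\rangle\,ds'\,ds .
$$
The same argument, applied to the solution $U$ itself, shows that the right side equals $\|P_NQ\|_{L^2}^2$. So $P_Nv(t_n)\to P_NQ$ in $L^2$ for each $N$.

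\emph{High frequencies.} Let $N\ge1$ and $h=N^{-2}$, and write $\delta_hu=u(\cdot+h)-u$. Since $u_t$ is bounded in $H^{-1}$, we have $\|\delta_hu(t)\|_{L^2}\lesssim h^{1/2}$. Moreover $|\delta_hF(u)|\le W|\delta_hu|$, with $W$ bounded in $L^\infty_tL^p_x$, where $\frac1p=\frac1q+\frac13$ and so $\frac32<p<2$. Let $(\sigma,p')$ be a Strichartz admissible pair. As $2<p'<3$, we have $4<\sigma<\infty$. Because $p>\frac32$, the Strichartz estimates on short intervals give, for every unit interval $I$,
$$
\|\delta_hF(u)\|_{L^\sigma(I,L^1)}\lesssim\|\delta_hu\|_{L^\sigma(I,L^{p'})}\lesssim h^{1/2}.
$$
Apply \eqref{dd} to $w=\delta_hv$, and split the double integral into the regions $s'-s\sim T$, with $T$ dyadic. By \eqref{kN} and H\"older's inequality in time, it is at most
$$
Ch\sum_TT^{-3/2}(1+NT)^{-3/2}\max(T,T^{1-1/\sigma})^2\lesssim hN^{-\nu},\qquad\nu=\frac12-\frac2\sigma>0 .
$$
Therefore $\|P_N\delta_hv(t)\|_{L^2}\le\|P_N\delta_hv(0)\|_{L^2}+CN^{-1-\nu/2}$. On the other hand, Duhamel's formula and Bernstein's inequality give
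$$
\|P_N\delta_hv(t)-(e^{ih\Delta}-1)P_Nv(t)\|_{L^2}\le h\sup_s\|P_NF(u(s))\|_{L^2}\lesssim N^{\beta-2}.
$$
On the support of $P_N$ we have $\frac14\le h|\xi|^2\le4$, so $|e^{-ih|\xi|^2}-1|\sim1$. We conclude that
$$
\sup_{t\ge0}N\|P_Nv(t)\|_{L^2}\lesssim N\|P_Nv(0)\|_{L^2}+N^{-\nu/2}+N^{\beta-1},
$$
which is square summable over dyadic $N\ge1$.

For $N<1$ we have $N\|P_Nv(t)\|_{L^2}\lesssim N$. Dominated convergence in $N$ now gives $v(t_n)\to Q$ in $\dot H^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $T_{max}<\infty$, then (i) holds by Lemma \ref{local} and mass conservation. Otherwise Proposition \ref{bdd} gives the bound in (ii). By Proposition \ref{comp}, the continuous curve $v$ is precompact in $\dot H^1$. Its set $\mathcal A$ of limit points as $t\to\infty$ is thus nonempty, compact and connected. It is contained in $\mathcal Q$ and satisfies \eqref{res}.

Suppose that $v(t_n)\to Q$ in $\dot H^1$. Then $u(t_n)\rightharpoonup Q$ in $H^1$, so the terms of $E$ containing $V$ and $g$ converge. Also $v(t_n)$ is asymptotically orthogonal to $e^{it_n\Delta}u_+$, both in $L^2$ and in $\dot H^1$. The conservation laws and the weak lower semicontinuity of $M$ give \eqref{dec}.
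\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $T_{max}=\infty$, then $\emptyset\ne\mathcal A\subset\mathcal Q(u_0)$ by \eqref{dec}. This proves (i).

In case (ii), a global solution has $\mathcal A=\{0\}$. Then $v(t)\to0$ in $\dot H^1$ and $u(t)\to0$ in $L^r(B)$, so $\|g|u(t)|^2\|_{L^{3/2}}\to0$. Under the stated condition on $V_-$, the group $e^{it(\Delta-V)}$ satisfies the global $L^2$ Strichartz estimates, including the endpoint \cite{H}. Thus, for large $T$ and all $T'>T$,
$$
\|u\|_{L^2([T,T'],L^6)}\le C\|u_0\|_{L^2}+\tfrac12\|u\|_{L^2([T,T'],L^6)} .
$$
Hence $u\in L^2([T,\infty),L^6)$ and $F(u)\in L^2([T,\infty),L^{6/5})$. The free Strichartz estimate and \eqref{duh2} give $v(t)\to0$ in $L^2$, and therefore in $H^1$.
\end{proof}

\end{document}
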